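\documentclass[a4paper, twoside, 11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{amsthm}
\usepackage{dsfont}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\be}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\1}{\mathds{1}}
\newcommand\dotprod[2]{\langle #1 , #2 \rangle}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\size}{size}

\begin{document}

\title{Multi-tiling by arbitrary translations and Riesz bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
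\keywords{Riesz bases, Tiling, Lattices, Box splines}

\begin{abstract}
A bounded, measurable set $S \subset \br^d$ is known to have a Riesz basis of exponentials if it multi-tiles $\br^d$ with a lattice. We show that the same is true when the translation set is \emph{arbitrary}. In fact we prove that every bounded multi-tile also multi-tiles with some lattice, which for convex polytopes answers a question of Gravin, Robins and Shiryaev. We also show that boundedness is needed: there are unbounded lattice multi-tiles with no Riesz basis of exponentials.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $S \subset \br^d$ be a set of finite, positive measure. For a countable set $\Gamma \subset \br^d$, the system
\[
E(\Gamma) = \{e_\gamma\}_{\gamma \in \Gamma}, \quad \; e_\gamma(x) = e^{2 \pi i \dotprod{\gamma}{x}},
\]
is called a \emph{Riesz basis} for $S$ if $f \mapsto \{\dotprod{f}{e_\gamma}\}$ is an isomorphism of $L^2(S)$ onto $\ell^2(\Gamma)$. Given a positive integer $k$, one says that $S$ \emph{$k$-tiles} $\br^d$ with the translation set $\Lambda$ if
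\begin{equation}
\sum_{\lambda \in \Lambda} \1_S(x - \lambda) = k \quad \text{(a.e.)}
\label{eq:tiling}
\end{equation}
We allow $\Lambda$ to have repeated points. We speak of a \emph{tiling} if $k=1$, and of a \emph{multi-tiling} if $k$ is not specified.

Fuglede \cite{fuglede} showed that if $S$ tiles with a lattice $L$, then $E(L^*)$ is an orthogonal basis in $L^2(S)$, where $L^*$ is the dual lattice. The corresponding result for multi-tiling is the following.

\begin{theorem*}[Grepstad and Lev \cite{gl1}, Kolountzakis \cite{kol2}]
If a bounded, measurable set $S$ multi-tiles $\br^d$ with a lattice $L$, then $S$ has a Riesz basis $E(\Gamma)$, where $\Gamma$ is a finite union of translates of $L^*$.
\end{theorem*}

The existence of a Riesz basis was proved in \cite{gl1} for Riemann measurable $S$. This assumption was removed in \cite{kol2}, where the above form of $\Gamma$ was obtained. An extension to locally compact abelian groups is given in \cite{aac}.

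\subsection{}
Riesz bases of exponentials are also known to exist for finite unions of intervals or of axis-parallel boxes \cite{kn1, kn2}, for Riemann measurable bounded remainder sets \cite{gl2}, and for centrally symmetric convex polytopes whose faces of all dimensions are centrally symmetric \cite{dl}. The first set without such a basis was found by Kozma, Nitzan and Olevskii \cite{kno}. Recently Ortega-Cerd\`a \cite{oc} and Wan \cite{wan} showed that the disk and the triangle are further examples; see also \cite{lee}.

The theorem above has two restrictions: the translations form a lattice, and the set is bounded. For orthogonal bases the first one cannot be removed, since there are tiles with no orthogonal basis of exponentials \cite{km}. There are also tiles which admit no periodic tiling \cite{gt}. The structure of general multi-tilings has been described on the line \cite{lm, kl}, and for convex polytopes in dimensions two and three outside some exceptional families \cite{kol1, gkrs}.

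As for the second restriction, Kolountzakis \cite[Open Problem 1]{kol2} asked whether it is needed. Agora, Antezana and Cabrelli \cite{aac} found an unbounded lattice multi-tile for which no finite union of translates of $L^*$ gives a Riesz basis. Bases of this particular form were studied further in \cite{cc, chm}. These results do not exclude a basis with other frequencies.

\subsection{}
In this paper we show that the first restriction can be removed, while the second one cannot.

\begin{theorem}
\label{thm:main}
Let $S$ be a bounded, measurable set which $k$-tiles $\br^d$ with an arbitrary translation set $\Lambda$. Then $S$ has a Riesz basis $E(\Gamma)$, where $\Gamma$ is a finite union of translates of a lattice.
\end{theorem}

Conversely, a set with a Riesz basis of this form is a multi-tile \cite{aac}. Thus the bounded sets having such a basis are exactly the bounded multi-tiles.

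Theorem \ref{thm:main} is a consequence of a result on tiling by functions. We say that $\Lambda$ has \emph{bounded density} if the number of its points in a unit ball is uniformly bounded.

\begin{theorem}
\label{thm:lattice}
Let $f \in L^1(\br^d)$ have compact support, and let $\Lambda$ have bounded density. Suppose that $\sum_{\lambda \in \Lambda} f(x - \lambda)$ is a.e.\ equal to a nonzero constant. Then there is a lattice $L$ such that $\sum_{l \in L} f(x - l)$ is a.e.\ equal to a nonzero constant.
\end{theorem}

If $S$ is bounded, then integrating \eqref{eq:tiling} over balls shows that $\Lambda$ has bounded density. So Theorem \ref{thm:lattice} applies to $f = \1_S$, and Theorem \ref{thm:main} follows from the lattice case quoted above. By \cite{gt}, the multiplicity cannot in general be preserved in the passage to a lattice.

We single out two consequences. The first says in particular that the implication ``tiling implies an orthogonal basis'' in Fuglede's conjecture becomes true in all dimensions if orthogonal bases are replaced by Riesz bases.

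\begin{corollary}
\label{cor:tile}
If a bounded, measurable set $S$ tiles $\br^d$ by translations, then $S$, and any finite union of disjoint translates of $S$, has a Riesz basis of exponentials.
\end{corollary}

\begin{corollary}
\label{cor:grs}
A polytope which multi-tiles $\br^d$ by translations also multi-tiles $\br^d$ with a lattice.
\end{corollary}

For convex polytopes, Corollary \ref{cor:grs} solves a problem of Gravin, Robins and Shiryaev \cite[Problem 7.3]{grs}. The case of convex polygons is due to Liu \cite{liu} and Yang \cite{yang}, and partial results in all dimensions were obtained by Chan \cite{chan}.

Our last result answers the question of Kolountzakis for arbitrary frequencies.

\begin{theorem}
\label{thm:unbounded}
For every $d \geq 1$ and $k \geq 2$ there is a measurable set which $k$-tiles $\br^d$ with the lattice $\bz^d$, and which has no Riesz basis of exponentials.
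\end{theorem}

For $k=1$ there is no such set, by Fuglede's theorem.

\section{Proof of Theorem \ref{thm:lattice}}

\subsection{}
Let $\mu = \sum_{\lambda \in \Lambda} \delta_\lambda$, so that $f * \mu$ is a nonzero constant. Then there is $R_0$ such that every ball of radius $R_0$ meets $\Lambda$. Integrating $f * \mu$ over large balls, we also see that $\hat f(0) \neq 0$, where $\hat f(\xi) = \int f e_{-\xi}$.

For a measure or a function $\nu$ we write $\Delta_v \nu = \nu - \delta_v * \nu$. Let $\beta_v$ be the uniform probability measure on the segment $[0,v]$, so that
\begin{equation}
\partial_v \beta_v = \delta_0 - \delta_v .
\label{eq:segment}
\end{equation}
A finite convolution of such measures is called a \emph{box spline}, and the vectors $v$ involved are its \emph{directions}. The empty convolution is $\delta_0$. By $\ell_A$ we denote the Lebesgue measure on an affine subspace $A$. Subspaces and spans are real unless otherwise stated.

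A subgroup of $\br^d$ will be called \emph{tame} if it has the form $V + \bq p_1 + \dots + \bq p_n$, where $V$ is a linear subspace and $n \geq 0$. The intersection of a tame group with a linear subspace is tame.

Let $B$ be tame. A \emph{relation modulo $B$} is a list of vectors $v_1, \dots, v_m \notin B$, $m \geq 1$, for which there is a box spline $\beta$ with directions in $B$ such that
\begin{equation}
\beta * \big( (\Delta_{v_1} \cdots \Delta_{v_m} \mu)|_{x+B} \big) = 0 \quad \text{for all } x \in \br^d .
\label{eq:relation}
\end{equation}
For example, let $\Lambda = \{(i + a_j, j) : i, j \in \bz\}$ with arbitrary $a_j$, as in a tiling by rows of squares. Then $(1,0)$ is a relation modulo $\{0\}$, and $(0,1)$ is a relation modulo $\br \times \{0\}$.

When an ultrafilter is given, ``most'' will mean ``all the members of some set in the ultrafilter''. A tame group $C$ will be called \emph{admissible} if there are a sequence $\xi_j \in \br^d$ with $\hat f(\xi_j) \neq 0$, and an ultrafilter on the indices $j$, such that for every finitely supported function $a$ on $\br^d$,
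\begin{equation}
\sum_x a(x) e_{-\xi_j}(x) = 0 \; \text{ for most } j
\quad \Longleftrightarrow \quad
\sum_{x \in y + C} a(x) = 0 \; \text{ for all } y.
\label{eq:admissible}
\end{equation}
In particular, if $x \in C$ then $e_{\xi_j}(x) = 1$ for most $j$. The choice $\xi_j = 0$ shows that $\br^d$ is admissible.

The theorem will be deduced from three lemmas.

\begin{lemma}
\label{lem:admissible}
Let $L$ be a lattice. Then either $\hat f$ vanishes on $qL^* \setminus \{0\}$ for some positive integer $q$, or there is an admissible group $C \neq \br^d$ which contains $L$.
\end{lemma}

\begin{lemma}
\label{lem:phi}
There is a $\bq$-linear map $\Phi : \br^d \to \br^d$ such that, for every tame $B$, each relation modulo $B$ contains a vector $v$ satisfying
\begin{equation}
\Phi(v) \in v + B, \qquad \Phi(\br v) \subset \bq v + B .
\label{eq:phi}
\end{equation}
\end{lemma}

\begin{lemma}
\label{lem:relation}
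Let $C$ be admissible, let $U$ be a subspace spanned by vectors from $C$, and let $B = U \cap C$. If $B \neq \br^d$, then there is a relation modulo $B$.
\end{lemma}

\subsection{}
Assume the lemmas for the moment. Put $U_0 = \{0\}$, and apply Lemmas \ref{lem:relation} and \ref{lem:phi} successively with $C = \br^d$ and $U = U_{i-1}$, $i = 1, \dots, d$. We obtain vectors $u_i \notin U_{i-1}$ and subspaces $U_i = U_{i-1} + \br u_i$ such that
\[
\Phi(u_i) \in u_i + U_{i-1}, \qquad \Phi(\br u_i) \subset \bq u_i + U_{i-1} .
\]
So each $U_i$ is invariant under $\Phi$, and the map induced on $U_i / U_{i-1}$ is a projection onto $\bq u_i$. Hence $(\Phi^2 - \Phi)^d = 0$. Take $p \in \bq[X]$ with $p \equiv 0 \bmod X^d$ and $p \equiv 1 \bmod (X-1)^d$. Then $\Psi = p(\Phi)$ is a projection, which induces the same maps on $U_i / U_{i-1}$ as $\Phi$ does. The vectors $\Psi(u_i) \in u_i + U_{i-1}$ form a basis of $\br^d$. Let $L$ be the lattice that they generate.

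If $y \in U_i$ lies in the range of $\Psi$, then $y = \Psi(y) \in \bq u_i + U_{i-1}$. Subtracting a rational multiple of $\Psi(u_i)$ we get an element of the range which lies in $U_{i-1}$. It follows that the range of $\Psi$ is the rational span $\bq L$ of $L$.

Suppose that an admissible group $C \neq \br^d$ contains $L$, and hence $\bq L$. Among the subspaces $U$ which are spanned by vectors from $C$ and satisfy $\Phi(U) \subset U \cap C$, choose a maximal one. The group $B = U \cap C$ is invariant under $\Phi$. By Lemmas \ref{lem:relation} and \ref{lem:phi} there is $v \notin B$ satisfying \eqref{eq:phi}. Since $p(1) = 1$ we have $\Psi(v) \in v + B$, so
\[
v \in \bq L + B \subset C .
\]
Therefore $v \notin U$. But $\Phi(U + \br v) \subset B + \bq v \subset (U + \br v) \cap C$, which contradicts the maximality of $U$.

By Lemma \ref{lem:admissible} we conclude that $\hat f$ vanishes on $qL^* \setminus \{0\}$ for some $q$. Thus the periodization of $f$ along $q^{-1} L$ is constant, and the constant is nonzero since $\hat f(0) \neq 0$. This is the assertion of Theorem \ref{thm:lattice}. It remains to prove the three lemmas.

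\subsection{}
For Lemma \ref{lem:admissible} we use the finiteness theorem for unit equations.

\begin{theorem*}[see Evertse, Schlickewei and Schmidt \cite{ess}]
Let $G$ be a finitely generated subgroup of $\bc^*$, and let $a_1, \dots, a_n \in \bc^*$. Then the equation $a_1 z_1 + \dots + a_n z_n = 1$ has only finitely many solutions $z_1, \dots, z_n \in G$ for which no nonempty subsum on the left vanishes.
\end{theorem*}

If the first alternative of the lemma fails, choose nonzero $\xi_j \in j! \, L^*$ with $\hat f(\xi_j) \neq 0$, and any non-principal ultrafilter. Let $H$ be the smallest subspace spanned by vectors from $L^*$ which contains most $\xi_j$, and let $C = \bq L + H^\perp$. Since $H \neq \{0\}$, the group $C$ has measure zero. If $x \in C$ then $e_{\xi_j}(x) = 1$ for most $j$, which gives the implication from right to left in \eqref{eq:admissible}.

Next, suppose that $e_{\xi_j}(x)$ has the same value $\zeta$ for most $j$. In the finitely generated group $\{e_\xi(x) : \xi \in L^*\}$, the element $\zeta$ is a $j!$-th power for infinitely many $j$, so $\zeta = 1$. By the minimality of $H$, the vectors $\xi_j \in H$ with $e_{\xi_j}(x) = 1$ span $H$. Hence $\dotprod{\xi}{x} \in \bq$ for all $\xi \in H \cap L^*$, which means that $x \in C$.

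If the other implication in \eqref{eq:admissible} fails, then there are points $x_0, \dots, x_n$, distinct modulo $C$, and nonzero $a_0, \dots, a_n$, such that $\sum_i a_i e_{-\xi_j}(x_i) = 0$ for most $j$. Take $n$ to be minimal. Then $n \geq 1$, and for most $j$ no proper subsum vanishes. Dividing by $-a_0 e_{-\xi_j}(x_0)$ and applying the theorem, we find that $e_{\xi_j}(x_0 - x_1)$ has the same value for most $j$. So $x_0 - x_1 \in C$, a contradiction. Lemma \ref{lem:admissible} is proved.

\subsection{}
We turn to Lemma \ref{lem:phi}, where the positivity of $\mu$ is used. We need the multi-dimensional form of van der Waerden's theorem.

\begin{theorem*}[Gallai, see \cite{ramsey}]
For any coloring of $\bz^n$ in finitely many colors and any finite set $F \subset \bz^n$, there are $x \in \bz^n$ and a positive integer $q$ such that $x + qF$ is monochromatic.
\end{theorem*}

Fix a map $\tau : \br^d \to \Lambda$ with $|\tau(x) - x| \leq R_0$. We first associate with each relation $v_1, \dots, v_m$ modulo $B$ a coloring of $\br^d$ in finitely many colors. To each color there will correspond a vector $v$ from the relation, such that any points $x, x'$ of this color satisfy
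\begin{equation}
\begin{aligned}
x' - x \in \br v \quad &\Longrightarrow \quad \tau(x') - \tau(x) \in \bz v + B, \\
x' - x \in \bz v \quad &\Longrightarrow \quad \tau(x') - \tau(x) \in x' - x + B .
\end{aligned}
\label{eq:coloring}
\end{equation}

Let $\beta$ be as in \eqref{eq:relation}, and $R = \diam \supp \beta$. For $y \in \br^d$ and a nonempty $I \subset \{1, \dots, m\}$, let $N(y,I)$ be the set of $n \in \bz^m$ such that $\Lambda$ contains a point
\begin{equation}
y + \sum_{i \in I} n_i v_i + b, \qquad b \in B, \; |b| \leq R .
\label{eq:witness}
\end{equation}
If $y \in \Lambda$ then the sets $N(y,I)$ cover $\bz^m$. Indeed, \eqref{eq:relation} remains true with $-n_i v_i$ in place of $v_i$. Take $x = y$ there and expand the product. The term $\beta * (\mu|_{y+B})$ gives positive mass to $y + \supp \beta$, hence some other term gives this set a nonzero mass, and this yields a point \eqref{eq:witness}.

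Fix a finitely additive, translation-invariant probability measure on all subsets of $\bz^m$. For each $x \in \br^d$ choose $I = I(x)$ such that $N(\tau(x), I)$ has measure at least $2^{-m}$. Put $v = v_{\min I}$ and
\[
y(x) = \tau(x) - \big\lfloor \dotprod{x}{v} / |v|^2 \big\rfloor \, v .
\]
The set $N(y(x), I)$ is a translate of $N(\tau(x), I)$, so it has the same measure.

Now fix $I$ and a line parallel to $v$, and let $x$ range over the points of this line with $I(x) = I$. The points $y(x)$ stay in a ball of radius $R_0 + |v|$. For a given $n$, points $y(x)$ which are distinct modulo $B$ give distinct points \eqref{eq:witness}, all in a ball of radius $R_0 + |v| + R$. If $M$ bounds the number of points of $\Lambda$ in such a ball, it follows that the $y(x)$ lie in at most $2^m M$ cosets of $B$. Number these cosets, separately for each $I$ and each line. Let the color of $x$ consist of $I(x)$ and of the number of $y(x) + B$. Then \eqref{eq:coloring} holds.

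Next, let $\alpha$ be a pair consisting of a finite set $A$ of nonzero vectors and a finite family of relations. Identify the group generated by $A$ with $\bz^n$. There are finitely supported functions $d_u, p_u : \bz^n \to \bq$, where $d_u$ is defined for all $u \in \bq^n$ and depends linearly on $u$, such that
\[
d_u = \Delta_u p_u, \qquad \sum_z p_u(z) = 1 \qquad (u \in A).
\]
To see this, take $\varphi \in C_c^\infty(\br^n)$ whose integer translates sum to $1$. Let $g$ be the convolution in $\br^n$ of $\varphi$ with all $\beta_u$, $u \in A$, and let $g_u$ be the same convolution with the factor $\beta_u$ omitted. By \eqref{eq:segment} we have $\partial_u g = \Delta_u g_u$. Restrict $\partial_u g$ and $g_u$ to $\bz^n$, and apply to their values a $\bq$-linear projection of $\br$ onto $\bq$.

Let $F$ be the union of the sets $\supp p_u$ and $u + \supp p_u$, $u \in A$. By Gallai's theorem, some set $x + qF$ is monochromatic in all the colorings associated with the relations in $\alpha$. Define a $\bq$-linear map on the rational span of $A$ by $\Phi_\alpha(u) = -q^{-1} \sum_z d_u(z) \tau(x + qz)$. For $u \in A$ we have
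\[
\Phi_\alpha(u) = \frac1q \sum_z p_u(z) \big( \tau(x + qz + qu) - \tau(x + qz) \big).
\]
So by \eqref{eq:coloring}, each relation in $\alpha$ contains a vector $v$ such that $\Phi_\alpha(u) \in \bq v + B$ for $u \in A \cap \br v$, and $\Phi_\alpha(v) \in v + B$ if $v \in A$.

Finally we pass to a limit. Order the pairs $\alpha$ by inclusion, take an ultrafilter containing all the sets $\{\alpha : \alpha \geq \alpha_0\}$, and let ${}^*\bq \subset {}^*\br$ be the corresponding ultrapowers. The maps $\Phi_\alpha$ define a $\bq$-linear map $\br^d \to ({}^*\br)^d$. Elements of ${}^*\bq$ which are independent over $\bq$ are also independent over $\br$, as one sees by applying $\bq$-linear functionals $\br \to \bq$ to the coefficients of a linear dependence. Hence there is an $\br$-linear map ${}^*\br \to \br$ which takes $1$ to $1$ and ${}^*\bq$ into $\bq$. Applied to each coordinate, it takes the ultrapower of any tame group into that group. Let $\Phi$ be the composition of the two maps. For a given relation the vector $v$ is the same for most $\alpha$, and this vector satisfies \eqref{eq:phi}. Lemma \ref{lem:phi} is proved.

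\subsection{}
The proof of Lemma \ref{lem:relation} requires some preparation. We first show how a uniqueness property leads to a difference equation.

Let $G$ be a vector space over $\bq$, and let $\pi$ be a homomorphism of $G$ onto $\br^s$, $s \geq 1$. We say that $g \in G$ lies \emph{over} a set if $\pi(g)$ belongs to this set. In this subsection $|\cdot|$ is the maximum norm on $\br^s$.

\begin{lemma}
\label{lem:annihilator}
Let $w : G \to \br$ take finitely many values, and let the number of points of $\supp w$ over a unit cube be uniformly bounded. Suppose that there is a positive integer $r$ with the following property: for any finitely supported $a : G \to \bq$ and any positive integer $R$, if $a * w$ vanishes over the frame $[-r, R+r)^s \setminus [0,R)^s$, then it vanishes over $[0,R)^s$. Then $\Delta_{v_1} \cdots \Delta_{v_m} w = 0$ for some nonzero $v_1, \dots, v_m \in G$.
\end{lemma}

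The dimension counts below are in the spirit of Elek \cite{elek}. The last step is the dilation argument of Kari and Szabados \cite{ks}, which goes back to Tijdeman \cite{tijdeman}.

\begin{proof}
Write $w = \theta_1 w_1 + \dots + \theta_t w_t$, where the $\theta_i$ are independent over $\bq$ and the $w_i$ are bounded and integer-valued. For rational $a$ we have $\supp (a * w_i) \subset \supp (a * w)$. It is enough to find a product of differences annihilating one given $u = w_i$.

Let $H$ be a subgroup of $G$ which $\pi$ maps isomorphically onto $\bz^s$. The abelian group $G/H$ is amenable. So, given a finite $K \subset G$ and $\varepsilon > 0$, there is a union $F$ of finitely many, say $N$, cosets of $H$, all but $\varepsilon N$ of which consist of points $g$ with $g + K \subset F$. Observe that each coset of $H$ has exactly one point over each half-open unit cube.

\emph{Step 1. There is a nonzero real $h \in \ell^2(G)$, supported over a bounded set, such that}
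\begin{equation}
\sum_g h(g - x) u(g) = 0 \quad \text{for all } x \in G .
\label{eq:ltwo}
\end{equation}
Choose $R$ with $2t \, ((R+2r)^s - R^s) < \frac34 R^s$, and let $X = \pi^{-1}([-R,R]^s)$. If there is no such $h$, then the restrictions to $X$ of the translates of $u$ span a dense subspace of $\ell^2(X)$. So $\norm{a * u - \delta_0}_{\ell^2(X)} \leq 1/2$ for some finitely supported rational $a$.

Let $K$ be the part of $\supp (a * w)$ over $[-R-r, R+r]^s$, and choose $F$ such that $F + K$ consists of at most $2N$ cosets. Let $F_R$ be the set of the $R^s N$ points of $F$ over $[0,R)^s$. The matrix $\big( (a * u)(g - g') \big)_{g, g' \in F_R}$ differs from the identity by a matrix whose squared Hilbert--Schmidt norm is at most $R^s N / 4$. Hence its kernel has dimension at most $R^s N / 4$.

On the other hand, for $c : F_R \to \bq$, the part of $\supp (c * a * w)$ over the frame lies in $F + K$. So the vanishing of $c * a * w$ over the frame amounts to fewer than $\frac34 R^s N$ rational linear equations in $c$. Some solution $c$ is therefore not in the kernel above. Then $c * a * u$, and hence $c * a * w$, does not vanish on $F_R$, contrary to the assumption.

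We may assume that $h(0) \neq 0$, and that $|\pi| \leq \rho$ on $\supp h$. Put
\[
P_x = \{ g \in \supp u : |\pi(g - x)| \leq \rho + 2 \},
\]
and let $n$ be a bound for the cardinalities of these sets. For $D \subset G$, the \emph{$D$-components} of $P_x$ are the connected components of the graph in which $g, g' \in P_x$ are joined if $g - g' \in D$.

\emph{Step 2. There is a finite set $D$ such that for every $x$ and every $D$-component $Y$ of $P_x$,}
\begin{equation}
\sum_{g \in Y} h(g - x - z) u(g) = 0 \quad \text{whenever } |\pi(z)| \leq 1 .
\label{eq:components}
\end{equation}
Let the finite sets $D_j$ increase to the countable set $\supp u - \supp u$, and suppose that the claim fails for each $D_j$ at some point $x_j$. After passing to a subsequence we have $P_{x_j} = \{g_j^1, \dots, g_j^l\}$, where $u(g_j^i)$ does not depend on $j$, the points $\pi(g_j^i - x_j)$ converge, and each difference $g_j^i - g_j^{i'}$ either is constant or eventually leaves every finite set. Call $i$ and $i'$ equivalent in the first case.

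Let $I$ be an equivalence class, $i_0 \in I$, and $|\pi(z)| \leq 1$. For large $j$ and $j'$, the point $x = x_j + z + g_{j'}^{i_0} - g_j^{i_0}$ satisfies $|\pi(x - x_{j'})| \leq 2$. So only points of $P_{x_{j'}}$ contribute to \eqref{eq:ltwo}. For $i \in I$ we have $g_{j'}^i - x = g_j^i - x_j - z$, while for $i \notin I$ we have $h(g_{j'}^i - x) \to 0$ as $j' \to \infty$. Thus for all large $j$, \eqref{eq:components} holds with $x = x_j$ and $Y = \{g_j^i : i \in I\}$. But for large $j$ each $D_j$-component of $P_{x_j}$ is a union of such sets, a contradiction.

\emph{Step 3. There is a nonzero, finitely supported $b : G \to \bz$ with $b * u = 0$.}
Now let $K$ be the set of sums of at most $n$ elements of $\pm D$, and choose $F$ accordingly. Let $F_1$ be the set of the $N$ points of $F$ over $[0,1)^s$. The matrix $\big( h(g - z) \big)_{g, z \in F_1}$ has trace $N h(0)$ and squared Hilbert--Schmidt norm at most $N \norm{h}^2$, so its rank is at least $N h(0)^2 / \norm{h}^2$.

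Call $g \in F$ \emph{bad} if $|\pi(g)| \leq \rho + 2$ and $g + K \not\subset F$. There are $O(\varepsilon N)$ bad points. If $\varepsilon$ is small, then some linear combination $h'$ of the functions $h(\cdot - z)$, $z \in F_1$, vanishes at all bad points but not on all of $F$. The function $h'' = \1_F h'$ is nonzero and finitely supported.

Let $Y$ be a $D$-component of $P_x$. If $Y - x \subset F$, then $\sum_{g \in Y} h''(g - x) u(g) = 0$ by \eqref{eq:components}. Otherwise all points of $(Y - x) \cap F$ are bad, and every term of this sum is zero. Summing over $Y$, we see that $h''$ satisfies \eqref{eq:ltwo}. These equations have integer coefficients, so they also have a nonzero, finitely supported integer solution. We let $b$ be its reflection.

\emph{Step 4.}
Let $M = \norm{b}_1 \norm{u}_\infty$ and $b_j = \sum_g b(g) \delta_{jg}$. If $b_j * u = 0$ and $p > M$ is a prime, then $b_{jp} * u \equiv b_j^{*p} * u = 0 \pmod p$, and hence $b_{jp} * u = 0$. It follows that $b_{1 + jq} * u = 0$ for all $j \geq 0$, where $q = M!$. Therefore
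\[
\sum_g b(g) \, \delta_g * P(\delta_{qg}) * u = 0
\]
for every polynomial $P$ with coefficients in the group ring of $G$. Fix $g_0 \in \supp b$ and take $P(X) = \prod (X - \delta_{qg})$, the product over the other points $g$ of $\supp b$. This gives $\prod \Delta_{q(g - g_0)} u = 0$.
\end{proof}

\subsection{}
We will apply Lemma \ref{lem:annihilator} to certain averages of an integer-valued measure, and so we must show that these averages take only finitely many values. This relies on the following decomposition, whose point is that the supports remain of finite measure. For a real function $F$ on a measure space, put
\[
\size(F) = \int \big( |F| + \1_{\{F \neq 0\}} \big).
\]

\begin{lemma}
\label{lem:decomposition}
Let $T_1, \dots, T_m$ be commuting, invertible, measure-preserving transformations, acting on functions by composition. If $\size(F) < \infty$ and $\prod_l (1 - T_l) F = 0$, then $F = F_1 + \dots + F_m$, where $T_l F_l = F_l$ and $\size(F_l) \leq C_m \size(F)$. The constant $C_m$ depends only on $m$.
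\end{lemma}

\begin{proof}
For $I \subset \{1, \dots, m\}$ and $n \in \bz^m$ write $T_I^n = \prod_{l \in I} T_l^{n_l}$. Let $\be_I$ be the orthogonal projection in $L^2$ onto the functions invariant under all $T_l$, $l \in I$. By the mean ergodic theorem it extends to a positive contraction on $L^1$, we have $\be_I \be_J = \be_{I \cup J}$, and for $g \in L^1$ the averages of $T_I^n g$ over large cubes in $n$ tend to $\be_I g$ in $L^1$ of any set of finite measure.

Let $g = |F| + \1_{\{F \neq 0\}}$, where we may assume that $F \neq 0$. Since $\prod_l (1 - T_l^{n_l}) F = 0$, we have $g \leq \sum_{I \neq \emptyset} T_I^n g$ for all $n$, and so $g \leq \sum_{I \neq \emptyset} \be_I g$. Put $M = 2^{m+1}$, $\delta = (2M)^{-m}$, and
\[
A_I = \big\{ \be_I g \geq \delta, \text{ and } \be_J g \leq M^{-1} \be_I g \text{ for all } J \supsetneq I \big\}, \qquad I \neq \emptyset .
\]
These sets cover $\{F \neq 0\}$, as one sees by choosing at each point a nonempty $I$ which maximizes $M^{|I|} \be_I g$. Fix $I$ such that $A = A_I$ satisfies $\int_A g \geq 2^{-m} \size(F)$. The set $A$ has measure at most $\size(F) / \delta$, and it is invariant under $T_l$, $l \in I$. So for each nonempty $J$ disjoint from $I$,
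\[
\int_A \be_J g = \int_A \be_{I \cup J} \, g \leq \frac1M \int_A \be_I g = \frac1M \int_A g .
\]
Hence there is $n$ for which the sum of $\int_A T_J^n g$ over all these $J$ is at most $\frac12 \int_A g$. Define
\[
F' = \1_A \prod_{l \notin I} (1 - T_l^{n_l}) F .
\]
Expanding the product we get
\[
\size(F - F') \leq \size(F) - \frac12 \int_A g \leq (1 - 2^{-m-1}) \size(F).
\]
Also $\prod_{l \in I} (1 - T_l) F' = 0$. Replacing $T_l$ by its powers and averaging, we obtain
\[
F' = \sum_{\emptyset \neq J \subset I} (-1)^{|J| + 1} \be_J F' .
\]
Each term is invariant under some $T_l$ and is supported in $A$, and its size is at most $(2^m + 1/\delta) \size(F)$. The function $F - F'$ again satisfies the assumptions, so we may iterate and sum the resulting geometric series.
\end{proof}

\begin{lemma}
\label{lem:levels}
Let $\beta$ be a box spline whose directions $v_1, \dots, v_m$ span $\br^n$, and let $K > 0$. Consider the discrete measures $\nu$ on $\br^n$ with integer weights, whose total variation on each open unit ball is at most $K$. There are only finitely many numbers $c$ such that $\beta * \nu = c \, \ell_{\br^n}$ for some such $\nu$.
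\end{lemma}

\begin{proof}
In this proof $U$ denotes a subspace spanned by some of the $v_l$. For $v_l \notin U$ put
\[
\sigma_{U,l} = (\delta_0 - \beta_{v_l}) * \sum_{j \in \bz} \ell_{U + j v_l} = \sum_{j \in \bz} \ell_{U + j v_l} - \kappa \, \ell_{U + \br v_l},
\]
where $\kappa = 1 / \operatorname{dist}(v_l, U)$. Then $\beta * \sigma_{U,l} = 0$. Let $O$ be an open ball containing $-\supp \beta$. We claim that there is $J = J(\beta, K)$ such that every possible value $c$ is attained by a measure $\nu$ which satisfies
\begin{equation}
\nu - c \, \ell_{\br^n} = \sum_{j} a_j \, \delta_{x_j} * \sigma_{U_j, l_j} \quad \text{on } O,
\label{eq:local}
\end{equation}
with real $a_j$ and at most $J$ terms.

The measures $\nu$ attaining the value $c$ form a translation-invariant space $\Omega$, which is compact and metrizable in the vague topology. Choose an invariant probability measure on $\Omega$; invariant null sets will be discarded when needed. Write $\omega - x$ for the translate of $\omega \in \Omega$ by $-x$. For a $U$-invariant Borel set $A \subset \Omega$, let $m_U(A)$ be the expected number of points $x$ in a half-open unit cube of $U^\perp$ such that $\omega - x \in A$. This (Palm) measure $m_U$ does not depend on the cube and is invariant under all translations. If $m_U(A) = 0$, then almost surely no translate of $\omega$ belongs to $A$.

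By a \emph{$U$-process} we mean a random measure
\[
\sum_{x \in U^\perp} F(\omega - x) \, \ell_{U + x},
\]
where $F$ is a $U$-invariant function of finite size with respect to $m_U$. We call this the size of the process. The sum is almost surely locally finite.

We construct $U$-processes $\nu_U$, of size bounded in terms of $\beta$ and $K$, such that almost surely
\begin{equation}
\beta * \sum_{\dim U = i} \nu_U = c \, \ell_{\br^n}, \qquad i = 0, 1, \dots, n.
\label{eq:stage}
\end{equation}
Start with $\nu_{\{0\}} = \omega$. Suppose that \eqref{eq:stage} holds for some $i < n$. Fix $U$ of dimension $i$, and apply the operator $\prod_{v_l \notin U} \partial_{v_l}$ to \eqref{eq:stage}. It annihilates the right hand side, and also the terms belonging to the other subspaces, since each of these contains some $v_l \notin U$. By \eqref{eq:segment} we get $\prod_{v_l \notin U} \Delta_{v_l} \nu_U = 0$. Lemma \ref{lem:decomposition} now gives $\nu_U = \sum_{v_l \notin U} \nu_{U,l}$, where $\nu_{U,l}$ is a $v_l$-periodic $U$-process of bounded size. Then $\beta_{v_l} * \nu_{U,l}$ is a $(U + \br v_l)$-process of bounded size. The difference
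\begin{equation}
\nu_{U,l} - \beta_{v_l} * \nu_{U,l}
\label{eq:difference}
\end{equation}
is a locally finite linear combination of translates of $\sigma_{U,l}$, and the expected number of these whose support meets $O$ is bounded. For $\dim U' = i + 1$, let $\nu_{U'}$ be the sum of all $\beta_{v_l} * \nu_{U,l}$ with $U + \br v_l = U'$. Then \eqref{eq:stage} holds for $i + 1$.

At the last stage $\nu_{\br^n} = c \, \ell_{\br^n}$. So $\omega - c \, \ell_{\br^n}$ is the sum of all the differences \eqref{eq:difference}. Choosing $\omega$ for which the number of terms meeting $O$ does not exceed its expectation, we obtain \eqref{eq:local}.

Both sides of \eqref{eq:local} are combinations of the Lebesgue measures on a bounded number of affine subspaces meeting $O$ (including points, and $\br^n$ itself). Define the \emph{type} of the representation to consist of the pairs $(U_j, l_j)$, the list of the affine subspaces meeting $O$ labeled by the terms they come from, the information on which of them coincide, and the weights of the atoms of $\nu$ in $O$. The positions of the subspaces are not recorded, so there are finitely many types.

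The Lebesgue measures on distinct affine subspaces meeting $O$ are linearly independent on $O$. Hence \eqref{eq:local} is equivalent to a system of linear equations for $c$ and the $a_j$ which depends only on the type. Suppose that $(\nu, c)$ and $(\nu', c')$ have representations of the same type. Then the numbers $c, a_j$ of the first may be combined with the positions $x_j'$ of the second:
\[
\nu' - c \, \ell_{\br^n} = \sum_j a_j \, \delta_{x_j'} * \sigma_{U_j, l_j} \quad \text{on } O .
\]
Convolving with $\beta$ and looking near the origin, we get $c' = c$. So the type determines $c$.
\end{proof}

\subsection{}
We now prove Lemma \ref{lem:relation}, by induction on $\dim U$. For each proper subspace $W$ of $U$ spanned by vectors from $C$, fix a relation modulo $W \cap C$, with box spline $\beta^W$. Let $X(W)$ be the list of those vectors of this relation which lie in $B$. They belong to $C$ but not to $W \cap C$, so they do not belong to $W$.

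Let $\mathcal W$ be the smallest family of subspaces of $U$ which contains $\{0\}$, and which together with any $W \neq U$ contains $W + \br v$ for all $v \in X(W)$. This family is finite. Let $D$ be the product of the operators $\Delta_v$ over all the vectors $v \notin B$ occurring in the relations for $W \in \mathcal W \setminus \{U\}$, counted with multiplicity, and of one more $\Delta_v$ with an arbitrary $v \notin B$. Put $\nu = D \mu$, so that $f * \nu = 0$, and write $\nu_x = \nu|_{x + B}$.

Each coset of $B$ is a union of cosets of $W \cap C$, translations permute the cosets, and $\Delta_v$ commutes with restriction to $x + B$ if $v \in B$. Therefore the relation for $W$ implies that
\[
\beta^W * \prod_{v \in X(W)} \Delta_v \, \nu_x = 0, \qquad W \in \mathcal W \setminus \{U\}, \; x \in \br^d .
\]
Let $\beta$ be a box spline whose directions lie in $B$ and span $U$, and which contains as factors all these $\beta^W$ and all $\beta_v$, $v \in X(W)$. By \eqref{eq:segment}, the measure $\beta * \nu_x$ on $x + U$ is annihilated by each of the operators $\prod_{v \in X(W)} \partial_v$.

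The polynomials $\prod_{v \in X(W)} \dotprod{v}{\xi}$ have no common zero $\xi \in U \setminus \{0\}$. Indeed, if $\xi$ is a common zero, then a maximal member of $\mathcal W$ orthogonal to $\xi$ must be $U$. So the Fourier transform of $\beta * \nu_x$ on $x + U$ is supported at the origin, and $\beta * \nu_x$ has a polynomial density. Its variation on unit balls is bounded, so the density is constant:
\begin{equation}
\beta * \nu_x = w(x) \, \ell_{x + U} .
\label{eq:w}
\end{equation}
(If $U = \{0\}$, then $\beta = \delta_0$ and \eqref{eq:w} is trivial.)

We view $w$ as a function on the rational vector space $G = \br^d / B$, and let $\pi : G \to U^\perp = \br^s$ be the orthogonal projection. By Lemma \ref{lem:levels}, $w$ takes finitely many values. If $w(x) \neq 0$, then $\nu$ has an atom in $x + B$ within distance $\diam \supp \beta$ of the point $\pi(x)$. Hence $\supp w$ has boundedly many points over each unit cube.

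Let us check the remaining assumption of Lemma \ref{lem:annihilator}, with $r$ such that the projection of $\supp f$ on $U^\perp$ lies in $(-r/2, r/2)^s$. Given $a$, lift it to a finitely supported measure on $\br^d$, and put $\nu' = a * \nu$ and $w' = a * w$. Then $f * \nu' = 0$, and \eqref{eq:w} holds for $\nu'$ and $w'$. Suppose that $w'$ vanishes over the frame around $[0,R)^s$. With $\xi_j$ as in \eqref{eq:admissible}, we have
\begin{equation}
(e_{-\xi_j} f) * \beta * (e_{-\xi_j} \nu') = 0 .
\label{eq:twisted}
\end{equation}

Take a large ball $Z$ about the origin, and let $x_1, \dots, x_N$ be representatives modulo $B$ of the atoms of $\nu'$ in $Z$. If $Z$ is large enough, they represent all the points of $\supp w'$ over $[0,R)^s$. For most $j$, the function $e_{-\xi_j}$ takes equal values at any two atoms in $Z$ which are congruent modulo $B$. For such $j$,
\[
\beta * (e_{-\xi_j} \nu') = \sum_i e_{-\xi_j}(x_i) \, w'(x_i) \, \ell_{x_i + U}
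\]
inside $Z$, except within a fixed distance of its boundary. So for large $Z$, \eqref{eq:twisted} gives $F_j * \rho_j = 0$ on the cube $Q = (-r/2, R + r/2)^s$, where
\[
F_j(y) = \int e_{-\xi_j} f \, d\ell_{y + U}, \qquad \rho_j = \sum_i e_{-\xi_j}(x_i) \, w'(x_i) \, \delta_{\pi(x_i)} .
\]

Let $\rho_j'$ be the restriction of $\rho_j$ to $[0,R)^s$. Since $\rho_j$ has no atoms in the frame, $F_j * \rho_j'$ agrees with $F_j * \rho_j$ on $Q$, and it vanishes outside $Q$. Thus $F_j * \rho_j' = 0$. Both factors have compact support, and $\int F_j = \hat f(\xi_j) \neq 0$, so taking Fourier transforms we get $\rho_j' = 0$. This means that for each $y \in [0,R)^s$,
\[
\sum_{\pi(x_i) = y} w'(x_i) \, e_{-\xi_j}(x_i) = 0 \quad \text{for most } j .
\]
The points $x_i$ in this sum are congruent modulo $U$ and distinct modulo $B = U \cap C$, hence they are distinct modulo $C$. By \eqref{eq:admissible} all the coefficients vanish. So $w' = 0$ over $[0,R)^s$, as required.

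If $s = 0$ there is no frame, and the same argument gives $w = 0$. If $s \geq 1$, Lemma \ref{lem:annihilator} gives vectors $v_1, \dots, v_m \notin B$ with $\Delta_{v_1} \cdots \Delta_{v_m} w = 0$. In both cases \eqref{eq:w} shows that the vectors occurring in $D$, together with the $v_i$ if there are any, form a relation modulo $B$. This proves Lemma \ref{lem:relation}, and with it Theorems \ref{thm:lattice} and \ref{thm:main}.

\section{Proof of Theorem \ref{thm:unbounded}}

\subsection{}
Call $E(\Gamma)$ a \emph{$K$-basis} for $S$ if the map $f \mapsto \{\dotprod{f}{e_\gamma}\}$ is an isomorphism of $L^2(S)$ onto $\ell^2(\Gamma)$, and both it and its inverse have norm at most $K$. It is then a $K$-basis for every translate of $S$ as well.

The next lemma uses the stationary method of Ortega-Cerd\`a \cite{oc}. The idea of approaching one boundary point along different sequences appears in Lee \cite{lee}. In those papers the obstruction is a pair of strictly nested subspaces, while here it is a packing bound in $\bc^k$.

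\begin{lemma}
\label{lem:packing}
Let $k \geq 2$, let $S$ be a bounded, measurable set with interior $S^\circ$ and closure $\overline S$, let $P$ be a finite set, and let $A$ be a Borel set disjoint from $P$. Suppose that for each $k$-element subset $p \subset P$ there is a bounded sequence $t_j$ such that the indicator functions of $S^\circ - t_j$ and of $\overline S - t_j$ both converge pointwise to $\1_{A \cup p}$. If $S$ has a $K$-basis, then the cardinality of $P$ is bounded in terms of $k$ and $K$.
\end{lemma}

\begin{proof}
We may assume that $P$ has at least $k$ points. Let $E(\Gamma)$ be a $K$-basis; the set $\Gamma$ is then separated. Let $M$ be an extreme point of the set of translation-invariant means on the bounded, uniformly continuous functions on $\br^d$. Let $\mathcal K$ be the Hilbert space obtained from these functions with the seminorm $M(|F|^2)^{1/2}$. The translations form a strongly continuous unitary group on $\mathcal K$; denote its spectral measure by $\Pi$. Since $M$ is extreme, the only invariant vectors are the constants, and so $\Pi(\{y\}) \mathcal K = \bc e_y$ for every $y$.

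If $\varphi_\gamma$ is a bounded family in the Schwartz space, then by the invariance of $M$ the mean of $\sum_\gamma \varphi_\gamma(\cdot - \gamma)$ depends only on the integrals $\int \varphi_\gamma$. So for a bounded sequence $h$ on $\Gamma$ we may define
\[
\norm{h}^2 = M \Big( \sum_\gamma |h_\gamma|^2 \, |\psi(\gamma - \cdot)|^2 \Big),
\]
where $\psi$ is any Schwartz function with $\norm{\psi}_2 = 1$. Let $\mathcal H$ be the resulting Hilbert space. We will take $\psi(x) = \varepsilon^{d/2} \psi_0(\varepsilon x)$, where $\hat \psi_0$ has compact support.

Let $F$ be a bounded function whose spectrum is a compact subset of $S^\circ - t$, and put $JF = F|_\Gamma$. For small $\varepsilon$, the functions $F \, \psi(\cdot - y)$ have their spectra in $S - t$. Applying the bounds of the $K$-basis to them, and taking the mean in $y$, we get
\begin{equation}
K^{-1} \norm{F} \leq \norm{JF} \leq K \norm{F} .
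\label{eq:sampling}
\end{equation}
In the same way, the Plancherel--P\'olya inequality shows that $J$ extends to a bounded operator $\Pi(Z) \mathcal K \to \mathcal H$, where $Z$ is a large open ball containing all the sets considered. By density, \eqref{eq:sampling} holds for all $F \in \Pi(S^\circ - t) \mathcal K$.

Now let $h$ be a bounded sequence, and let $\hat \theta \in C_c^\infty(Z)$ satisfy $0 \leq \hat \theta \leq 1$ and $\hat \theta = 1$ on $S - t$. Then
\[
\sum_\gamma |h_\gamma \psi(\gamma - y)|^2 \leq K^2 \, \Big\| \sum_\gamma h_\gamma \psi(\gamma - y) \, \theta(\cdot - \gamma) \Big\|_2^2 .
\]
The function on the right differs from $F \, \psi(\cdot - y)$ by $O(\varepsilon)$ in $L^2$, uniformly in $y$, where $F = \sum_\gamma h_\gamma \theta(\cdot - \gamma)$. Taking the mean and letting $\varepsilon \to 0$ gives $\norm{h} \leq K \norm{F}$. By the above property of $M$, we have $F = \big( \int \hat \theta \, d\Pi \big) J^* h$. Letting $\hat \theta$ decrease to the indicator function of $\overline S - t$, we obtain
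\begin{equation}
\norm{h} \leq K \, \norm{\Pi(\overline S - t) J^* h}, \qquad h \in \mathcal H .
\label{eq:interpolation}
\end{equation}

Put $t = t_j$ in \eqref{eq:sampling} and \eqref{eq:interpolation}. Both spectral projections converge strongly to $\Pi(A \cup p)$. Hence for every $p$, the operator $J$ maps
\[
\Pi(A \cup p) \mathcal K = \Pi(A) \mathcal K \oplus \operatorname{span} \{e_y : y \in p\}
\]
onto $\mathcal H$, with the bounds \eqref{eq:sampling}. So the orthogonal complement of $J \Pi(A) \mathcal K$ in $\mathcal H$ has dimension $k$. The projections of the vectors $J e_y$, $y \in P$, on this complement have norms at most $K$. Since any two points of $P$ lie in a common $p$, their mutual distances are at least $\sqrt2 / K$. This bounds their number.
\end{proof}

\subsection{}
Let $\mathcal T$ be the space of sets which $k$-tile $\br^d$ with $\bz^d$, with the metric $\mes (S \triangle S')$. This space is complete. Its elements correspond to the measurable maps $p$ from $[0,1)^d$ to the $k$-element subsets of $\bz^d$, by $S = \bigcup_x (x + p(x))$. The step maps, which are constant on each of finitely many axis-parallel boxes, are dense in $\mathcal T$.

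Fix $K$, a step map $p$, and a point $x_0$ interior to one of its boxes. Let $I_j$ be the cube of side $4^{-j}$ centered at $t_j = x_0 + 2^{-j} (1, \dots, 1)$. Take a large finite set $P \subset \bz^d$, and a sequence $p_j$ of $k$-element subsets of $P$ in which each such subset occurs infinitely often. Redefine $p$ to be $p_j$ on $I_j$, for all $j \geq j_0$. We obtain a bounded set $S \in \mathcal T$, which is arbitrarily close to the original one if $j_0$ is large.

If $y \in \bz^d$, then $y + t_j$ lies in $S^\circ$ when $y \in p_j$, and outside $\overline S$ otherwise. If $y \notin \bz^d$, then near $y + x_0$ the set $S$ is a finite union of boxes, so either $y + t_j \in S^\circ$ for all large $j$, or $y + t_j \notin \overline S$ for all large $j$. Let $A$ be the set of $y \notin \bz^d$ of the first kind. Lemma \ref{lem:packing} applies, along the subsequences on which $p_j$ is constant. So if $P$ is large enough, then $S$ has no $K$-basis.

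We claim that the same is true in a neighborhood of $S$. Otherwise there are sets $S_n \to S$ with $K$-bases $E(\Gamma_n)$. For distinct $\gamma, \gamma' \in \Gamma_n$ we have
\[
\sqrt2 / K \leq \norm{e_\gamma - e_{\gamma'}}_{L^2(S_n)} \leq C(S) \, |\gamma - \gamma'| + 2 \mes (S_n \setminus S)^{1/2},
\]
so for large $n$ the sets $\Gamma_n$ are uniformly separated. A subsequence of them converges locally to a set $\Gamma$. The bounds $K^{-1} \norm{c} \leq \norm{\sum c_\gamma e_\gamma} \leq K \norm{c}$ for finite sums pass to the limit. For $f \in L^2(S)$, the Plancherel--P\'olya inequality gives
\[
\sum_{\gamma \in \Gamma} |\dotprod{f}{e_\gamma}|^2 = \lim_{n} \sum_{\gamma \in \Gamma_n} |\dotprod{f \1_{S_n}}{e_\gamma}|^2 \geq K^{-2} \norm{f}^2 .
\]
Thus $E(\Gamma)$ is a $K$-basis for $S$, a contradiction.

We have shown that for every $K$, the sets having a $K$-basis are nowhere dense in $\mathcal T$. By Baire's theorem, a generic set in $\mathcal T$ has no Riesz basis of exponentials. Theorem \ref{thm:unbounded} is proved.

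\section{Remarks}

1.\ The map $\Phi$ was constructed from $\Lambda$ alone, and $\bq L$ is the kernel of $(\Phi - 1)^d$. So the lattice in Theorem \ref{thm:lattice} can be taken to be $q^{-1} L$, where $L$ depends only on $\Lambda$, and only the integer $q$ depends on $f$. The proof gives no bound for $q$, nor for the Riesz constants in Theorem \ref{thm:main}.

2.\ The case $U = \{0\}$ of Lemma \ref{lem:relation} says that the translation set of any multi-tiling by a bounded, measurable set satisfies $\Delta_{v_1} \cdots \Delta_{v_m} \sum_\lambda \delta_\lambda = 0$ for some nonzero vectors $v_i$. For tilings of $\bz^d$ this is a theorem of Kari and Szabados \cite{ks}.

3.\ Multi-tiling is not necessary for the existence of a Riesz basis with general frequencies. A union of two intervals with rationally independent endpoints has such a basis \cite{kn1}. It does not multi-tile with a lattice, and so by Theorem \ref{thm:lattice} it does not multi-tile at all.

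\end{document}
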